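# The sharp logarithmic threshold for the cubic NLS on the line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-dimensional cubic NLS, focusing or defocusing, is globally well-posed in the space of $q\in H^{-1/2}(\mathbb R)$ with $\|P_{>N}q\|_{H^{-1/2}}^2=o(1/\log N)$. This space contains $H^s$ for every $s>-\frac12$. For Sobolev spaces with Fourier weight $\omega(\langle\xi\rangle)/\langle\xi\rangle$, we show that global well-posedness holds if $\omega\gtrsim\log$ and that norm inflation occurs otherwise.

## 1. Introduction

We study
$$iq_t+q_{xx}=2\sigma|q|^2q,\qquad x\in\mathbb R,\quad \sigma=\pm1. \tag{NLS}$$
Let $\Phi_t$ be its classical global flow on $H^\infty=\bigcap_nH^n$. We write
$$\ell(k)=1+\log k,\qquad \langle\xi\rangle_k=\sqrt{k^2+\xi^2},\qquad\langle\xi\rangle=\langle\xi\rangle_1,$$
and $P_{>N}$, $P_{\le N}$ denote sharp Fourier projections.

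Call $\omega:[1,\infty)\to[1,\infty)$ *admissible* if it is continuous and nondecreasing and, for some $\alpha<1$, satisfies $\omega(\lambda\rho)\lesssim\lambda^\alpha\omega(\rho)$ for all $\lambda,\rho\ge1$. Define
$$\|f\|_{\mathcal H_\omega}^2=\int\frac{\omega(\langle\xi\rangle)}{\langle\xi\rangle}|\hat f(\xi)|^2\,d\xi .$$
The choice $\omega(\rho)=\rho^{1+2s}$ gives $H^s$ for $-\frac12\le s<0$. The choices $\omega=\ell^\beta$ give logarithmic refinements of the scaling-critical space $H^{-1/2}$.

### Previous results

Christ, Colliander and Tao [3] proved short-time a priori bounds and existence of weak solutions in $H^s$ for $s>-\frac1{12}$. Koch and Tataru obtained such bounds for $s\ge-\frac16$ [10] and then for $s\ge-\frac14$ [11]. Global bounds for $s>-\frac12$ are due to Killip, Vişan and Zhang [8] and to Koch and Tataru [12]. Ifrim, Martinez and Tataru [6] recently proved them for small data for a class of non-integrable defocusing equations.

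The best well-posedness theorem in Sobolev spaces is that of Harrop-Griffiths, Killip and Vişan [5]: for every $s>-\frac12$, $\Phi$ extends to a jointly continuous map $\mathbb R\times H^s\to H^s$. Each of the almost critical spaces treated by Oh and Wang [14] lies in one of these $H^s$. For $s\le-\frac12$ there is norm inflation [4, 9, 13].

In the logarithmic scale $\mathcal H_{\ell^\beta}$, a priori bounds were proved for $\beta=3$ in [8], together with a Besov variant. Kishimoto [9, Appendix B] proved norm inflation for $\beta<\frac12$ and pointed out the remaining gap. To my knowledge, well-posedness was not known for any $\beta$.

### New results

Set
$$\nu_k(f)^2=\int\frac{|\hat f|^2}{\langle\xi\rangle_k}\,d\xi,\qquad 
\|f\|_{X,K}^2=\sup_{k\ge K}\ell(k)\nu_k(f)^2,\qquad
\|f\|_{\mathcal H_\omega,K}^2=\int\frac{\omega(\langle\xi\rangle_K)}{\langle\xi\rangle_K}|\hat f|^2\,d\xi,$$
and
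$$X=\big\{f\in H^{-1/2}:\ \|P_{>N}f\|_{H^{-1/2}}^2=o(1/\log N)\big\},\qquad\|f\|_X=\|f\|_{X,1}.$$
For example, $X$ contains every $f$ with $\hat f\in L^2_{\rm loc}$ and $\hat f(\xi)=o(1/\log|\xi|)$.

**Theorem 1.** *Let $(E,E_0)=(X,X)$, or let $(E,E_0)=(\mathcal H_\omega,\mathcal H_\ell)$ with $\omega$ admissible and $\inf\omega/\ell>0$. For either sign $\sigma$, the flow $\Phi$ extends uniquely to a jointly continuous map $\mathbb R\times E\to E$. There are $c,C>0$, depending only on $E$, such that*
$$\sup_{t\in\mathbb R}\|\Phi_tq\|_E\le C\lambda^{1/2}\|q\|_E\qquad\text{whenever }q\in E,\ \lambda\ge1,\ \|q\|_{E_0,\lambda}<c. \tag{1.1}$$
*For every $q\in E$ this condition holds for all large $\lambda$, uniformly on compact sets. If $E=\mathcal H_\omega$ and $\omega/\ell\to\infty$, it holds uniformly on bounded sets.*

**Theorem 2.** *Let $\omega$ be admissible with $\inf\omega/\ell=0$. For either sign $\sigma$ and every $\varepsilon>0$, there are $q\in C_c^\infty$ and $t\in(0,\varepsilon)$ such that*
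$$\|q\|_{\mathcal H_\omega}<\varepsilon,\qquad \|\Phi_tq\|_{\mathcal H_\omega}\ge\sup_{k\ge1}\omega(k)^{1/2}\nu_k(\Phi_tq)>\varepsilon^{-1}.$$

Together the theorems decide well-posedness for every admissible weight. In particular, for $\beta\ge0$, **(NLS) is well-posed in $\mathcal H_{\ell^\beta}$ if and only if $\beta\ge1$.** Theorem 2 also shows that the logarithm in the norm of $X$ cannot be weakened.

As in [5], solutions are the unique limits of smooth solutions. The nonlinearities of the approximating solutions therefore converge in distributions, to a limit independent of the approximation. In the borderline spaces $X$ and $\mathcal H_\ell$ we do not claim bounds that are uniform on large balls. Unlike [3], Theorem 1 uses complete integrability. Theorem 2 does not.

### Method

We use the commuting flows method of Killip and Vişan [7], with the regularized flows of [5]. Conserved quantities are integrated in the spectral parameter, as in [8, 12].

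The main new step is to compare the two flows through the products $AB$ and $|B|^2$ of the components of a Jost function. These products are related to the spin variable of Zakharov and Takhtajan [16]. The singular term $|q|^2$ drops out of their evolution equations, so the local smoothing and tightness arguments of [5] are not needed.

From the classical theory [2] we use only the Strichartz estimates and global well-posedness in $H^n$, $n\ge1$, with smooth dependence on the data.

## 2. Norms and products

We have
$$\tfrac12\|P_{>k}f\|^2_{H^{-1/2}}\le\nu_k(f)^2\le\|P_{>\sqrt k}f\|^2_{H^{-1/2}}+2k^{-1/2}\|f\|^2_{H^{-1/2}}.$$
Thus $X$ is the Banach space of those $f\in H^{-1/2}$ with $\|f\|_{X,K}\to0$ as $K\to\infty$. Since $\ell(k)/k$ is nonincreasing,
$$\|f\|_{X,K}\le\|f\|_{\mathcal H_\ell,K}\le(\ell(K)/K)^{1/2}\|f\|_2. \tag{2.1}$$
We also have
$$|\hat g|\le\frac{|\xi|}{\langle\xi\rangle_K}|\hat f|\ \Longrightarrow\ \|g\|_X\le\|f\|_{X,K}, \tag{2.2}$$
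$$\|f\|_X\lesssim\ell(K)\big(\|f\|_1+K^{-1/2}\|f\|_2\big). \tag{2.3}$$
In both estimates the range $k\ge K$ is immediate. For $k\le K$, use $\nu_k(g)\le\nu_K(f)$ in (2.2), and $\nu_k(f)^2\lesssim\ell(K)\|f\|_1^2+K^{-1}\|f\|_2^2$ in (2.3).

Let $E$ be as in Theorem 1. Then $L^2\subset E\subset E_0\subset X$. The norms $\|f\|_{E,K}$ are $O(\|f\|_E)$ and tend to zero as $K\to\infty$, hence do so uniformly on compact sets. Moreover $\|P_{>K}f\|_E\lesssim\|f\|_{E,K}$. Therefore $H^\infty$ is dense in $E$, and
$$\|f\|_E\lesssim C_K\|f\|_{H^{-1}}+\|f\|_{E,K}. \tag{2.4}$$

Write $f^{(\lambda)}(x)=\lambda^{-1}f(x/\lambda)$. Then $(\Phi_tq)^{(\lambda)}=\Phi_{\lambda^2t}(q^{(\lambda)})$ and $\nu_k(f^{(\lambda)})=\nu_{k\lambda}(f)$. For $\lambda\ge1$, a change of variables gives
$$\lambda^{-1/2}\|f\|_E\lesssim\|f^{(\lambda)}\|_E\le\min\big(\|f\|_E,\|f\|_{E,\lambda}\big). \tag{2.5}$$

Let $Y=H^{1/2}+W^{1,\infty}$, with the usual norm of a sum of spaces.

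**Lemma 3.** *For $f\in L^2$ and $L\ge1$:*

(a) $\|fg\|_{H^{-1/2}}\lesssim\|f\|_X\|g\|_Y$;

(b) $\|fg\|_{H^{-1}}\lesssim\|f\|_{H^{-1/2}}\|g\|_Y$ *and* $\|fg\|_{H^{1/4}}\lesssim\|f\|_{H^{1/2}}\|g\|_Y$;

(c) $\|(2\pm\partial)^{-1}(fg)\|_1\lesssim\|f\|_{H^{-1/2}}\|g\|_{H^{1/2}}$;

(d) $\big\|\int_{-\infty}^xfg\big\|_Y\lesssim\|f\|_X\|g\|_{H^{1/2}}$;

(e) $\big\|\int_{-\infty}^xfg\big\|_Y\lesssim L\|f\|_X\|g\|_2+\|f\|_{X,L}\|g\|_{H^{1/2}}$.

*Proof.* Functions in $W^{1,\infty}$ are multipliers on $H^{\pm1/2}$. Part (b) follows from this, duality, and the standard inclusions $H^1\cdot H^{1/2}\subset H^{1/2}$ and $H^{1/2}\cdot H^{1/2}\subset H^{1/4}$. Part (c) follows by duality, since $(2\mp\partial)^{-1}$ maps $L^\infty$ to $W^{1,\infty}$.

For (a), it suffices to bound $\int fgh$ for $g,h\in H^{1/2}$. For $j\ge0$ write $g_{\le j}=P_{\le2^j}g$ and $g_j=g_{\le j}-g_{\le j-1}$, with $g_{\le-1}=0$. Then
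$$gh=\sum_j(g_{\le j}h_j+g_jh_{\le j-1}).$$
The two sums are treated alike, so we consider the first. Put $a_j=2^{-j/2}\|f_{\le j+1}\|_2$ and $b_j=2^{j/2}\|g_j\|_2$. Then
$$\sum_{j\ge n}a_j^2\lesssim\nu_{2^n}(f)^2\lesssim\frac{\|f\|_X^2}{1+n}.$$
By the Bernstein and Cauchy–Schwarz inequalities,
$$\Big|\sum_j\int fg_{\le j}h_j\Big|^2\lesssim\|h\|_{H^{1/2}}^2\sum_ja_j^2\Big(\sum_{i\le j}b_i\Big)^2\lesssim\|h\|_{H^{1/2}}^2\|f\|_X^2\sum_{i,i'}\frac{b_ib_{i'}}{1+i+i'}.$$
Hilbert's inequality bounds the last sum by $C\|g\|_{H^{1/2}}^2$.

For $F\in L^1$ and $F_j=(2+\partial)^{-j}F$, we have
$$\int_{-\infty}^xF=F_1+2F_2+4\int_{-\infty}^xF_2,\qquad\|F_2\|_{L^1\cap L^\infty}\lesssim\|F_1\|_1.$$
Hence $\|\int_{-\infty}^xF\|_Y\lesssim\|F\|_{H^{-1/2}}+\|F_1\|_1$. With (a) and (c), this proves (d).

For (e), apply (d) and (2.2) to $P_{>L}f$. For the remaining part, use $\|gP_{\le L}f\|_{L^1\cap L^2}\lesssim L\|f\|_{H^{-1/2}}\|g\|_2$. ∎

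## 3. Jost functions and a priori bounds

Put $r=\sigma\bar q$ and
$$\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad Q=\begin{pmatrix}0&q\\r&0\end{pmatrix},\qquad U(k)=k\sigma_3+Q.$$
For every $k$, (NLS) is equivalent to the Zakharov–Shabat equation [15]
$$Q_t=V_x-[U(k),V], \tag{3.1}$$
with
$$V=V(k)=i\big[(2k^2-qr)\sigma_3+2kQ+\sigma_3Q_x\big]. \tag{3.2}$$

For $k>0$ and $q\in L^2$, the Jost function $\phi=(A,B)^T$ is defined by
$$A=1+\int_{-\infty}^xqB,\qquad B=(2k+\partial)^{-1}(rA). \tag{3.3}$$
It satisfies $\phi_x=(U(k)-k)\phi$ and $\phi(-\infty)=(1,0)^T$.

Eliminating $B$ gives a Volterra equation $A=1+\mathcal TA$ on bounded continuous functions, with $\|\mathcal T^n\|\le(\|q\|_2^2/2k)^n/n!$. So there is a unique bounded solution, and it depends smoothly on $q$ in the real sense. By induction using (3.3), the map
$$H^n\ni q\mapsto(A,A',B)\in L^\infty\times H^n\times H^{n+1}\qquad(n\ge0)$$
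is smooth and bounded on bounded sets.

Differentiation shows that
$$D:=|A|^2-\sigma|B|^2=1+4k\sigma\int_{-\infty}^x|B|^2. \tag{3.4}$$
Define
$$a=A(+\infty)=1+\int qB,\qquad\mathcal B_k(q)=\sqrt k\,\|B\|_2.$$
Then $|a|^2=1+4\sigma\mathcal B_k^2$.

**Lemma 4.** *Fix $k>0$. Suppose $q\in C^1_tH^1_x$ satisfies (3.1) with some matrix $V$ such that $V-v\sigma_3\in H^1_x$ for a constant $v$. Then $\phi_t=(V-v)\phi$, and $\mathcal B_k$ is conserved.*

*Proof.* By (3.1), $z=\phi_t-(V-v)\phi$ solves $z_x=(U-k)z$. It is bounded and vanishes at $-\infty$. It therefore solves the homogeneous form of (3.3), so $z=0$. Letting $x\to+\infty$ gives $a_t=0$. ∎

From now on $\delta>0$ is a sufficiently small absolute constant.

**Lemma 5.** *Let $q,\tilde q\in H^1$ have $X$-norm at most $\delta$. At $k=1$,*
$$\|A-1\|_Y+\|B\|_{H^{1/2}}\lesssim\nu_1(q),\qquad\|A-\tilde A\|_Y+\|B-\tilde B\|_{H^{1/2}}\lesssim\|q-\tilde q\|_X. \tag{3.5}$$
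*For all $k\ge1$ we have $D,|a|^2\in[\frac12,\frac32]$ and*
$$|\mathcal B_k(q)-b_k(q)|\lesssim\nu_k(q)^2,\qquad\text{where }\ b_k(q)^2=\int\frac{k|\hat q|^2}{4k^2+\xi^2}\,d\xi. \tag{3.6}$$

*Proof.* Lemma 3(a),(d) give
$$\|B\|_{H^{1/2}}\lesssim\nu_1(q)+\delta\|A-1\|_Y,\qquad\|A-1\|_Y\lesssim\delta\|B\|_{H^{1/2}}.$$
These norms are finite, so the first estimate in (3.5) follows. The second follows in the same way after subtracting the equations (3.3). By Lemma 3(b),
$$\|B-(2+\partial)^{-1}r\|_2\lesssim\|r(A-1)\|_{H^{-1}}\lesssim\nu_1(q)^2.$$
With (3.4), this proves the remaining claims for $k=1$. For general $k$, use $\phi(x;k,q)=\phi(kx;1,q^{(k)})$ and (2.5). ∎

Call a continuous curve in $H^1$ *isospectral* if $\mathcal B_k$ is constant along it for almost every $k\ge1$. By Lemma 4, $H^\infty$ solutions of (NLS) are isospectral.

**Proposition 6.** *Let $(E,E_0)$ be as in Theorem 1. If $q(t)$ is isospectral and $\|q(0)\|_{E_0}$ is sufficiently small, depending only on $E$, then*
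$$\|q(t)\|_{E,K}\lesssim\|q(0)\|_{E,K}\qquad\text{uniformly in $t$ and }K\ge1.$$

*Proof.* Let $\omega$ be admissible and $\rho=\langle\xi\rangle_K$. Splitting the integrals at $k=\rho$ gives
$$\int_K^\infty\frac{\omega(k)\,dk}{4k^2+\xi^2}\approx\frac{\omega(\rho)}\rho,\qquad\int_K^\infty\frac{\omega(k)}{k^2+\xi^2}\frac{dk}k\lesssim\frac{\omega(\rho)\ell(\rho)}{\rho^2}.$$
The first relation gives
$$\int_K^\infty b_k^2\,\omega(k)\frac{dk}k\approx\|q\|_{\mathcal H_\omega,K}^2. \tag{3.7}$$
The second, with the Minkowski and Cauchy–Schwarz inequalities, gives
$$\Big(\int_K^\infty\nu_k^4\,\omega(k)\frac{dk}k\Big)^{1/2}\lesssim\int\frac{\sqrt{\omega(\rho)\ell(\rho)}}{\rho}|\hat q|^2\,d\xi\le\|q\|_{\mathcal H_\ell}\|q\|_{\mathcal H_\omega,K}.$$
By (3.6), whenever $\|q\|_{\mathcal H_\ell}$ is small,
$$\int_K^\infty\mathcal B_k^2\,\omega(k)\frac{dk}k\approx\|q\|^2_{\mathcal H_\omega,K}. \tag{3.8}$$

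For $X$, use (3.7) with $\omega=1$, together with
$$\int_L^\infty\nu_k^4\frac{dk}k\le\|q\|_{X,L}^4\int_L^\infty\frac{dk}{k\,\ell(k)^2}=\frac{\|q\|_{X,L}^4}{\ell(L)}.$$
It follows that, whenever $\|q\|_X$ is small,
$$\sup_{L\ge K}\ \ell(L)\int_L^\infty\mathcal B_k^2\frac{dk}k\approx\|q\|_{X,K}^2. \tag{3.9}$$

The left sides of (3.8) and (3.9) are constant along the curve. A continuity argument with $K=1$ shows that $\|q(t)\|_{E_0}\lesssim\|q(0)\|_{E_0}$. Hence (3.8) or (3.9) applies at every time and for every $K$. ∎

Fix $c_0>0$ so small that Proposition 6 applies in $X$ when $\|q(0)\|_X\le c_0$, and gives $\|q(t)\|_X\le\delta/2$.

## 4. The regularized flows

Let $q\in H^1$, $\|q\|_X\le\delta$ and $\kappa\ge1$. Define the right Jost function $\phi^+=(B^+,A^+)^T$ by
$$(A^+,B^+)(x)=(A,B)(-x;\kappa,\check q),\qquad\check q(x)=-r(-x).$$
It solves $\phi^+_x=(U(\kappa)+\kappa)\phi^+$, tends to $(0,1)^T$ at $+\infty$, and obeys the bounds of Lemma 5.

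The matrix $\Theta=(\phi,\phi^+)$ has constant determinant $a\neq0$. Set
$$G=\Theta\sigma_3\Theta^{-1}=\begin{pmatrix}1+\gamma&g\\h&-1-\gamma\end{pmatrix},\qquad\gamma=\frac{2BB^+}a,\quad g=-\frac{2AB^+}a,\quad h=\frac{2BA^+}a. \tag{4.1}$$
Then $G_x=[U(\kappa),G]$, that is,
$$g'=2\kappa g-2q(1+\gamma),\qquad h'=-2\kappa h+2r(1+\gamma),\qquad\gamma'=qh-rg. \tag{4.2}$$
Let $P=\kappa(G-\sigma_3)$.

**Lemma 7.** $\|P-Q\|_X\lesssim\|q\|_{X,\kappa}$.

*Proof.* First let $\kappa=1$ and $\nu=\nu_1(q)$. By (4.1), (3.5) and $H^{1/2}\subset L^4$, we have $\|\gamma\|_{L^1\cap L^2}\lesssim\nu^2$. By (4.2) and Lemma 3(a),
$$\|(g,h)\|_{H^{1/2}}\lesssim\nu+\delta\|\gamma\|_{H^{1/2}},\qquad\|\gamma\|_{H^{1/2}}\lesssim\nu^2+\delta\|(g,h)\|_{H^{1/2}}.$$
Thus $\|\gamma\|_{H^{1/2}}\lesssim\nu$. By Lemma 3(b),(c), the functions $(2-\partial)^{-1}(q\gamma)$ and $(2+\partial)^{-1}(r\gamma)$ are $O(\nu^2)$ in $L^1\cap L^2$.

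Rescaling, we obtain for general $\kappa$
$$P=\begin{pmatrix}0&\frac{2\kappa}{2\kappa-\partial}q\\ \frac{2\kappa}{2\kappa+\partial}r&0\end{pmatrix}+P^{\rm err},\qquad\|P^{\rm err}\|_1+\kappa^{-1/2}\|P^{\rm err}\|_2\lesssim\nu_\kappa(q)^2.$$
By (2.2), the first matrix differs from $Q$ by $O(\|q\|_{X,\kappa})$ in $X$. By (2.3), $\|P^{\rm err}\|_X\lesssim\ell(\kappa)\nu_\kappa^2\le\|q\|^2_{X,\kappa}$. ∎

Define the antilinear operations
$$\begin{pmatrix}A\\B\end{pmatrix}^\sharp=\begin{pmatrix}\sigma\bar B\\\bar A\end{pmatrix},\qquad\begin{pmatrix}m_{11}&m_{12}\\m_{21}&m_{22}\end{pmatrix}^\sharp=\begin{pmatrix}\bar m_{22}&\sigma\bar m_{21}\\\sigma\bar m_{12}&\bar m_{11}\end{pmatrix}.$$
They respect products, and $Q^\sharp=Q$, $\sigma_3^\sharp=-\sigma_3$. For real $k$ we have $U(k)^\sharp=U(-k)$ and $V(k)^\sharp=V(-k)$. In particular $G^\sharp_x=[U(-\kappa),G^\sharp]$.

For real $k\neq\pm\kappa$, set
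$$\begin{aligned}V_\kappa(k)&=i\kappa^3\Big[\frac G{\kappa-k}-\frac{G^\sharp}{\kappa+k}\Big]-2i\kappa^2\sigma_3\\&=i\Big[\frac{2\kappa^2k^2}{\kappa^2-k^2}\sigma_3+\frac{\kappa^2}{\kappa-k}P-\frac{\kappa^2}{\kappa+k}P^\sharp\Big].\end{aligned} \tag{4.3}$$
Then $V_\kappa(k)^\sharp=V_\kappa(-k)$. The equations for $G$ and $G^\sharp$ give
$$\partial_xV_\kappa-[U(k),V_\kappa]=i\kappa^2[\sigma_3,P+P^\sharp-2Q].$$
So (3.1), with $V_\kappa$ in place of $V$, is equivalent to
$$q_t=F_\kappa(q):=2i\kappa^2\big(\kappa g+\kappa\sigma\bar h-2q\big). \tag{4.4}$$

**Lemma 8.** *For $q\in H^\infty$ with $\|q\|_X\le c_0$, equation (4.4) has a global isospectral solution $\Psi_t^\kappa q\in H^\infty$. For two such data,*
$$\|\Psi^\kappa_tq-\Psi^\kappa_t\tilde q\|_X\le e^{C_\kappa|t|}\|q-\tilde q\|_X. \tag{4.5}$$
*For fixed $t$, the curve $p(s)=\Phi_s\Psi^\kappa_{t-s}q$ satisfies (3.1), in the time variable $s$, with $V$ replaced by $W=V-V_\kappa$. Moreover $\|p(s)\|_{X,K}\lesssim\|q\|_{X,K}$ and $\|p(s)\|_X\le\delta/2$.*

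*Proof.* By (4.1), $F_\kappa$ is a smooth vector field on $\{q\in H^n:\|q\|_X<\delta\}$ for each $n\ge1$. Its local solutions are isospectral by Lemma 4, so they stay in $\|q\|_X\le\delta/2$.

By (3.5), Lemma 3(b) and scaling, the map $q\mapsto(g,h)$ is bounded and Lipschitz from the $X$-norm to $L^2$. Gronwall's inequality then gives (4.5), and also an $L^2$ bound on bounded time intervals. Since $\|(g,h)\|_{H^{n+1}}$ is bounded in terms of $\kappa$ and $\|q\|_{H^n}$, induction bounds every $H^n$ norm on bounded time intervals. So the solution is global.

The bounds on $p(s)$ follow from Proposition 6, because $p(s)$ is joined to $q$ by an isospectral curve.

Along an (NLS) solution, Lemma 4 and its counterpart at $+\infty$ give $\Theta_t=V(\kappa)\Theta-2i\kappa^2\Theta\sigma_3$. Hence $G_t=[V(\kappa),G]$. Using (4.2), its off-diagonal entries are
$$g_t=i\big[(4\kappa^2-2qr)g-2(2\kappa q+q')(1+\gamma)\big]=i(g''-4qrg+2q^2h),$$
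$$h_t=i\big[2(2\kappa r-r')(1+\gamma)-(4\kappa^2-2qr)h\big]=-i(h''-4qrh+2r^2g).$$
Therefore $y=i(g+\sigma\bar h)$ solves the linearized equation
$$y_t=i(y''-4\sigma|q|^2y-2\sigma q^2\bar y).$$
So does $y=iq$. By uniqueness for this linear equation, $d\Phi_s(f)F_\kappa(f)=F_\kappa(\Phi_sf)$ for $f=\Psi^\kappa_{t-s}q$. The chain rule now gives
$$p_s=i(p''-2\sigma|p|^2p)-F_\kappa(p),$$
which is (3.1) with $W$. ∎

## 5. Comparing the two flows

In this section Jost functions are taken at $k=1$, and $\kappa\ge2$. Put
$$d(q,\tilde q)=\|AB-\tilde A\tilde B\|_2+\big\||B|^2-|\tilde B|^2\big\|_2.$$

**Lemma 9.** *If $q\in H^\infty$ and $\|q\|_X\le c_0$, then*
$$d(\Phi_tq,\Psi_t^\kappa q)\lesssim\big[\,|t|\,(\|q\|_{X,\kappa}+\kappa^{-1})\big]^{1/9}.$$

*Proof.* We work along the curve $p(s)$ of Lemma 8, which joins $\Psi^\kappa_tq$ to $\Phi_tq$. Write $\epsilon=\|q\|_{X,\kappa}+\kappa^{-1}$.

The terms $qr$ and $Q_x$ in (3.2) disappear on differentiating in $k$. Thus, for $|k|\le1$,
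$$\partial_kW=c(k)\sigma_3+R(k),$$
where
$$c(k)=4ik\Big(1-\frac{\kappa^4}{(\kappa^2-k^2)^2}\Big),\qquad R(k)=i\Big(2Q-\frac{\kappa^2P}{(\kappa-k)^2}-\frac{\kappa^2P^\sharp}{(\kappa+k)^2}\Big).$$
The function $c$ is odd and $O(\kappa^{-2})$. Lemmas 7 and 8 give $\|R(k)\|_X\lesssim\epsilon$. Applying Lemma 3(a) and then Lemma 3(b), and using (3.5), we obtain
$$\|\det(R\phi,\phi)\|_{H^{-1}}+\|\det(R\phi,\phi^\sharp)\|_{H^{-1}}\lesssim\epsilon. \tag{5.1}$$

By Lemma 4,
$$\phi_s=(W(1)-v)\phi,\qquad\phi^\sharp_s=(W(-1)+v)\phi^\sharp,\qquad v=-\frac{2i}{\kappa^2-1}.$$
We shall use that $\det(My,z)+\det(y,Mz)=0$ for every traceless matrix $M$.

Since $2AB=\det(\sigma_3\phi,\phi)$,
$$2(AB)_s=\det([\sigma_3,W(1)]\phi,\phi)-4vAB.$$
Differentiating $Q_s=W_x-[U,W]$ in $k$ gives $[\sigma_3,W]=\partial_x\partial_kW-[U,\partial_kW]$. Together with $\phi_x=(U(1)-1)\phi$, this yields
$$2(AB)_s=(\partial_x+2)\det\big(\partial_kW(1)\phi,\phi\big)-4vAB. \tag{5.2}$$
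Since $D=\det(\phi,\phi^\sharp)$ and $c$ is odd,
$$D_s=\det\big((W(1)-W(-1))\phi,\phi^\sharp\big)=\int_{-1}^1\det(R(k)\phi,\phi^\sharp)\,dk. \tag{5.3}$$

Recall that $D_x=4\sigma|B|^2$. By (5.1)–(5.3), the $s$-derivatives of $AB$ and $|B|^2$ are $O(\epsilon)$ in $H^{-2}$. Both functions are bounded in $H^{1/4}$ by Lemma 3(b). Interpolation completes the proof. ∎

Next we recover the potential, including its phase, from $AB$ and $|B|^2$.

**Lemma 10.** *Let $q,\tilde q\in H^\infty$ have $X$-norm at most $\delta$, and suppose $\mathcal B_1(q)=\mathcal B_1(\tilde q)$. Then for all $L\ge1$,*
$$\|q-\tilde q\|_{H^{-1}}\lesssim L\,d(q,\tilde q)+\|q\|_{X,L}+\|\tilde q\|_{X,L}+L^{-1/4}.$$

*Proof.* Set
$$N=A\overline{\tilde B}-\bar B\tilde A,\qquad T=A\overline{\tilde A}-\sigma\bar B\tilde B.$$
Write $\Delta$ for the difference between a quantity for $q$ and the same quantity for $\tilde q$. Expanding, and using $|A|^2=D+\sigma|B|^2$, we find
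$$|N|^2=|\Delta(AB)|^2-\sigma(\Delta|B|^2)^2-\Delta D\cdot\Delta|B|^2.$$
The last term is a multiple of $\partial_x(\Delta D)^2$. It integrates to zero, because $\Delta D$ vanishes at $\pm\infty$ by (3.4) and the hypothesis. Hence $\|N\|_2\le d(q,\tilde q)$.

Equations (3.3) give
$$N'+2N=\sigma(\tilde qT-q\bar T),\qquad T'=\overline{\tilde q}N-q\bar N+4\sigma\bar B\tilde B,$$
and the definitions give $\tilde D\bar B=T\overline{\tilde B}-N\overline{\tilde A}$. It follows that $S=N/\tilde D$ and $Z=T/\tilde D-1$ satisfy
$$Z'=(\overline{\tilde q}-f_1)S-q\bar S,\qquad Z(-\infty)=0, \tag{5.4}$$
$$(2+\partial)S=\sigma(\tilde q-q+\tilde qZ-q\bar Z)-f_2S. \tag{5.5}$$
Here $f_1=4\sigma\overline{\tilde A}\tilde B/\tilde D$ and $f_2=4\sigma|\tilde B|^2/\tilde D$. Both are $O(\delta)$ in $L^2$, and hence in $X$.

We know that $S\in H^1$ and $Z\in W^{1,\infty}$. Lemma 3(a),(d) give
$$\|Z\|_Y\lesssim\delta\|S\|_{H^{1/2}},\qquad\|S\|_{H^{1/2}}\lesssim\delta\big(1+\|Z\|_Y+\|S\|_{H^{1/2}}\big).$$
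So $\|S\|_{H^{1/2}}\lesssim1$. Now apply Lemma 3(e) to (5.4), using (2.1) for $f_1$:
$$\|Z\|_Y\lesssim L\|S\|_2+\|q\|_{X,L}+\|\tilde q\|_{X,L}+L^{-1/4}.$$
Finally, (5.5), Lemma 3(b) and $L^1\subset H^{-1}$ give $\|q-\tilde q\|_{H^{-1}}\lesssim\|S\|_2+\|Z\|_Y$. Since $\|S\|_2\le2d(q,\tilde q)$, the lemma follows. ∎

## 6. Proof of Theorem 1

Let $q\in E$, and let $q_n\in H^\infty$ converge to $q$ in $E$. The sequence is precompact, so $\sup_n\|q_n\|_{E_0,\lambda}\to0$ as $\lambda\to\infty$. By (2.5), after one rescaling we may assume that $\|q_n\|_X\le c_0$ and that Proposition 6 applies in $E$ to every $q_n$. Precompactness also gives
$$\epsilon_K:=\sup_n\big(\|q_n\|_{X,K}+\|q_n\|_{E,K}\big)\to0\qquad(K\to\infty).$$

Fix $t_0>0$. For $\kappa\ge2$, both flows conserve $\mathcal B_1$. Lemmas 9 and 10 therefore give
$$\sup_n\sup_{|t|\le t_0}\|\Phi_tq_n-\Psi^\kappa_tq_n\|_{H^{-1}}\lesssim L\big[t_0(\epsilon_\kappa+\kappa^{-1})\big]^{1/9}+\epsilon_L+L^{-1/4}.$$
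The right side can be made arbitrarily small by choosing first $L$ and then $\kappa$. For fixed $\kappa$, (4.5) shows that $\Psi^\kappa_tq_n$ is Cauchy in $C([-t_0,t_0];X)$. Hence $\Phi_tq_n$ is Cauchy in $C([-t_0,t_0];H^{-1})$.

By (2.4) and Proposition 6,
$$\|\Phi_tq_n-\Phi_tq_m\|_E\lesssim C_K\|\Phi_tq_n-\Phi_tq_m\|_{H^{-1}}+\epsilon_K.$$
So the sequence is Cauchy in $C([-t_0,t_0];E)$. Undo the scaling and call the limit $\Phi_tq$. Interlacing two approximating sequences shows that the limit depends only on $q$.

Now let $q_n\to q$ be any convergent sequence in $E$. Choose $\tilde q_n\in H^\infty$ with
$$\sup_{|t|\le t_0}\|\Phi_t\tilde q_n-\Phi_tq_n\|_E<1/n.$$
Then $\tilde q_n\to q$, so $\Phi_tq_n\to\Phi_tq$ in $C([-t_0,t_0];E)$. This proves joint continuity. The extension is unique by density.

For smooth $q$, (1.1) follows by applying Proposition 6 to $q^{(\lambda)}$ and using (2.5). The general case follows by passing to the limit. Uniformity of $\lambda$ on compact sets was noted in Section 2.

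Finally, splitting at $\langle\xi\rangle=R$ gives
$$\|q\|^2_{\mathcal H_\ell,\lambda}\le\Big(\frac{R\,\ell(\lambda)}\lambda+\sup_{\rho\ge R}\frac{\ell(\rho)}{\omega(\rho)}\Big)\|q\|^2_{\mathcal H_\omega}.$$
This proves uniformity on bounded sets when $\omega/\ell\to\infty$. ∎

## 7. Proof of Theorem 2

We send a fast wave packet across one half of an odd profile resembling $1/x$. The packet rotates the phase of that half and so destroys the cancellation at low frequencies. This is a high–high–medium to low interaction, the type singled out in [6]. For earlier uses of approximate solutions and geometric optics in norm inflation, see [1, 4]. The notation of Sections 3–6 is not used here.

### Parameters

Let $p$ be a large absolute constant, fixed below. Taking minimizers of $\omega/\ell$ on $[1,n]$, we obtain a sequence $\Lambda\to\infty$ with
$$\frac{\omega(\Lambda)}{\ell(\Lambda)}=\min_{[1,\Lambda]}\frac\omega\ell\to0.$$
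All limits below are along this sequence. Put
$$M=\Lambda^{1/(p+1)},\quad N=M^p,\quad J=\log M,\quad\Omega=\omega(\Lambda),$$
$$\eta=(\Omega/J)^{1/2},\qquad\theta=\eta/\Omega,\qquad\mu^2=\eta/(\Omega J).$$
Then $\eta,\theta,\mu\to0$. The minimizing property gives
$$\omega(M^{1/2})\gtrsim_p\Omega. \tag{7.1}$$

Let $\chi\in C_c^\infty([-2,2])$ be even, nonincreasing on $[0,\infty)$, and equal to $1$ on $[-1,1]$. Set
$$u_0(x)=\mu\,\frac{\chi(x)-\chi(Mx)}x.$$
This function is odd, supported in $M^{-1}\le|x|\le2$, and nonnegative for $x>0$. Moreover
$$\int_0^\infty u_0=\mu J,\qquad|\hat u_0(\xi)|=\mu\Big|\int_{\xi/M}^\xi\hat\chi\Big|\lesssim\mu\min\big(|\xi|,1,M/|\xi|\big). \tag{7.2}$$

### An approximate solution

Fix a real $\psi\in C_c^\infty((2,4))$ with $4\int\psi(y)^2\,dy/y=1$. Let $s_0=1/(4M)$ and $t_1=(1-s_0)/N$. For $0\le t\le t_1$, write $s=s_0+Nt\in[s_0,1]$ and define
$$\varphi=\frac{x^2}{4s},\qquad a=\sqrt{\theta/s}\;\psi(x/s)\,e^{-2i\sigma\theta\psi(x/s)^2\log s},$$
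$$u=u_0\exp\Big(-4i\sigma\int_{s_0}^s|a|^2\,ds'\Big),\qquad\zeta=-\sigma a^2\bar u/\varphi_x^2.$$
On the support of $a$ we have $1\le\varphi_x\le2$. These functions satisfy
$$\varphi_s+\varphi_x^2=0,\qquad i(a_s+2\varphi_xa_x+\varphi_{xx}a)=2\sigma|a|^2a,$$
$$iu_s=4\sigma|a|^2u,\qquad-2\varphi_x^2\zeta=2\sigma a^2\bar u.$$
Set
$$q_{\rm app}=w+u+N^{-1}e^{2iN\varphi}\zeta,\qquad w=N^{1/2}e^{iN\varphi}a.$$

Let $\mathcal R=(i\partial_t+\partial_x^2)q_{\rm app}-2\sigma|q_{\rm app}|^2q_{\rm app}$. The four identities above cancel, in order, the terms of $\mathcal R$ carrying the factors $N^{5/2}e^{iN\varphi}$, $N^{3/2}e^{iN\varphi}$, $N$ and $Ne^{2iN\varphi}$. Every other term carries at most the power $N^{1/2}$.

The amplitudes $a,u,\zeta$ are supported in $|x|\le4$. There, their derivatives and those of $\varphi$ in $(s,x)$, up to order two, are $O(M^C)$. Here and below, exponents $C$ are independent of $p$. Since $t_1\le1/N$, for $p$ large we get
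$$\|\mathcal R\|_{L^1_tL^2_x}\lesssim M^CN^{-1/2},\qquad\int_0^{t_1}\|q_{\rm app}\|_\infty^2\,dt\lesssim J.$$

Let $q$ be the exact solution with $q(0)=q_{\rm app}(0)$, and put $e=q-q_{\rm app}$. Divide $[0,t_1]$ into $O(J)$ intervals, on each of which $\int\|q_{\rm app}\|_\infty^2\,dt$ is below a small absolute constant. On such an interval, with left endpoint $\tau$, the Strichartz estimates give
$$\|e\|_{\mathcal S}\lesssim\|e(\tau)\|_2+\|\mathcal R\|_{L^1_tL^2_x}+\|e\|_{\mathcal S}^3,\qquad\mathcal S=L^\infty_tL^2_x\cap L^4_tL^\infty_x.$$
By a continuity argument, each interval costs a constant factor as long as $e$ stays small. The total cost is $e^{O(J)}\le M^C$. We can therefore fix $p$ so large that, for large $M$,
$$\|e\|_{L^\infty_tL^2_x}+\|N^{-1}\zeta\|_{L^\infty_tL^2_x}\le M^{-1}. \tag{7.3}$$
One integration by parts gives $|\hat w(t,\xi)|\lesssim M^CN^{-1/2}$ for $|\xi|\le N/2$. We take $p$ large enough that this is also at most $M^{-1}$. From now on, constants may depend on $p$ and $\omega$.

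### The norms

We show that the rescaled solution $Mq(M^2t,Mx)$ exhibits norm inflation. Define
$$\|f\|_*^2:=\|f^{(1/M)}\|^2_{\mathcal H_\omega}=\int m|\hat f|^2\,d\xi,\qquad m(\xi)=\frac{M\omega(\langle M\xi\rangle)}{\langle M\xi\rangle}.$$
Since $MN=\Lambda$ and $\omega$ is admissible,
$$m\lesssim M,\qquad m(\xi)\lesssim\Omega\Big(\frac1{|\xi|+M^{-1}}+\frac1N\Big).$$
By the first bound, the terms in (7.3) are $o(1)$ in $\|\cdot\|_*$. By the second bound and (7.2),
$$\|u_0\|_*^2\lesssim\mu^2\Omega J=\eta.$$
Using $\|w\|_2^2\lesssim N\theta$ and the bound on $\hat w$ for $|\xi|\le N/2$, we also get
$$\|w(t)\|_*^2\lesssim\Omega\theta+\Omega JM^{-2}=\eta+o(1).$$
Hence $\|q(0)\|_*\to0$.

For $M^{-1}\le x\le2$ we have $4\int_{s_0}^1|a|^2\,ds=\theta$, while $a=0$ for $x<0$. So at time $t_1$,
$$u=u_0+f,\qquad f=(e^{-i\sigma\theta}-1)\,u_0\mathbf 1_{x>0}.$$
The preceding estimates therefore show that $\|q(t_1)-f\|_*\to0$.

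For $|\xi|\le\frac12$ we have $\cos(x\xi)\ge\cos1$ on the support of $u_0$. So (7.2) gives $|\hat f(\xi)|\gtrsim\theta\mu J$ there. Taking $k=M^{1/2}$ and using (7.1),
$$\omega(k)\,\nu_k(f^{(1/M)})^2=\omega(k)\int\frac{|\hat f|^2\,d\xi}{\sqrt{M^{-1}+\xi^2}}\gtrsim\Omega\theta^2\mu^2J^3=\eta^{-1}\to\infty.$$
Since $\omega(k)^{1/2}\nu_k\le\|\cdot\|_{\mathcal H_\omega}$, the same divergence holds with $q(t_1)$ in place of $f$.

Thus the data $q(0)^{(1/M)}\in C_c^\infty$ tend to zero in $\mathcal H_\omega$, while at the times $t_1/M^2\to0$ their solutions satisfy $\sup_k\omega(k)^{1/2}\nu_k\to\infty$. ∎

## References

1. R. Carles, T. Kappeler, *Norm-inflation for periodic NLS equations in negative Sobolev spaces*, arXiv:1507.04218.
2. T. Cazenave, *Semilinear Schrödinger Equations*, Courant Lecture Notes 10, AMS, 2003.
3. M. Christ, J. Colliander, T. Tao, *A priori bounds and weak solutions for the nonlinear Schrödinger equation in Sobolev spaces of negative order*, J. Funct. Anal. 254 (2008); arXiv:math/0612457.
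4. M. Christ, J. Colliander, T. Tao, *Ill-posedness for nonlinear Schrödinger and wave equations*, arXiv:math/0311048.
5. B. Harrop-Griffiths, R. Killip, M. Vişan, *Sharp well-posedness for the cubic NLS and mKdV in $H^s(\mathbb R)$*, Forum Math. Pi 12 (2024), e6.
6. M. Ifrim, R. Martinez, D. Tataru, *Global solutions for 1D cubic defocusing dispersive equations, Part V: low regularity NLS*, arXiv:2608.17156.
7. R. Killip, M. Vişan, *KdV is well-posed in $H^{-1}$*, Ann. of Math. 190 (2019).
8. R. Killip, M. Vişan, X. Zhang, *Low regularity conservation laws for integrable PDE*, Geom. Funct. Anal. 28 (2018); arXiv:1708.05362.
9. N. Kishimoto, *A remark on norm inflation for nonlinear Schrödinger equations*, Commun. Pure Appl. Anal. 18 (2019); arXiv:1806.10066.
10. H. Koch, D. Tataru, *A priori bounds for the 1D cubic NLS in negative Sobolev spaces*, Int. Math. Res. Not. (2007), rnm053.
11. H. Koch, D. Tataru, *Energy and local energy bounds for the 1-d cubic NLS equation in $H^{-1/4}$*, Ann. Inst. H. Poincaré C 29 (2012).
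12. H. Koch, D. Tataru, *Conserved energies for the cubic nonlinear Schrödinger equation in one dimension*, Duke Math. J. 167 (2018).
13. T. Oh, *A remark on norm inflation with general initial data for the cubic nonlinear Schrödinger equations in negative Sobolev spaces*, Funkcial. Ekvac. 60 (2017).
14. T. Oh, Y. Wang, *Global well-posedness of the one-dimensional cubic nonlinear Schrödinger equation in almost critical spaces*, J. Differential Equations 269 (2020).
15. V. E. Zakharov, A. B. Shabat, *Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media*, Soviet Phys. JETP 34 (1972).
16. V. E. Zakharov, L. A. Takhtajan, *Equivalence of the nonlinear Schrödinger equation and the equation of a Heisenberg ferromagnet*, Theoret. Math. Phys. 38 (1979).
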